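\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\Qbar{\overline{\Q}}
\def\OL{\mathcal{O}}
\def\GL{\mathrm{GL}}
\def\Or{\mathrm{O}}
\def\Sym{\mathrm{Sym}}
\def\Ind{\mathrm{Ind}}
\def\ad{\mathrm{ad}}
\def\val{\mathrm{val}}
\def\rbar{\overline{r}}
\def\rhobar{\overline{\rho}}
\def\eps{\epsilon}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\bR{\mathbf{R}}
\def\hot{\mathbin{\widehat{\otimes}}}
\def\BdR{B^{+}_{\mathrm{dR}}}

\begin{document}

\title[A quantitative even Fontaine--Mazur theorem]{A quantitative form of the Fontaine--Mazur conjecture for even Galois representations}
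\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rhobar$ be a two-dimensional mod-$p$ Galois representation of a totally real field which is even at some real place. Assuming that $p>7$ and that $\Sym^2\rhobar$ satisfies the Taylor--Wiles hypothesis, we prove that the coefficient ring of any potentially semi-stable deformation of $\rhobar$ with distinct Hodge--Tate weights is killed by $p^m$, where $m$ is polynomial in the weight and the level. Nothing is assumed about the field or about $\rhobar$ at the places above $p$. We deduce the oddness of representations with infinite but slowly growing ramification, and we prove an analogue for orthogonal representations of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $F^+$ be a totally real field, and let
$$\rho: G_{F^+}\rightarrow \GL_2(\Qbar_p)$$
be continuous, irreducible, and ramified at only finitely many places. If $\rho$ is potentially semi-stable with distinct Hodge--Tate weights above $p$, the conjectures of Fontaine and Mazur~\cite{FM} predict that $\rho$ is odd at every real place and modular. Much is known about modularity once oddness is granted; see~\cite{KisinFM,Pan} and the introduction of~\cite{Thorne}. Oddness itself was proved by Calegari, first for ordinary representations~\cite{Cal1}, and then in Theorem~1.2 of~\cite{Cal2} under four assumptions. Two are global: $p>7$, and $\Sym^2\rhobar$ is irreducible over $F^+(\zeta_p)$. Two are local: $p$ splits completely in $F^+$, and no $\rhobar|G_v$ with $v|p$ is a twist of an extension of $1$ by the mod-$p$ cyclotomic character $\omega$. The last assumption was inherited from~\cite{KisinFM}, whose local results have since been extended (see for example~\cite{Paskunas}).

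Calegari's theorem says that an even $\rhobar$ cannot be lifted all the way to characteristic zero within certain local conditions. It does not say how far $\rhobar$ \emph{can} be lifted. If the conditions at $p$ are dropped there are lifts to characteristic zero~\cite{R}. If they are kept there are still lifts modulo every power of $p$, provided that the level is allowed to grow (Proposition~\ref{prop:lower}). The main result of this paper is that the lifting process must stop after a number of steps which is polynomial in the weight and the level.

Fix $\rhobar:G_{F^+}\rightarrow\GL_2(\F)$ with $\F$ finite of characteristic $p$. A \emph{datum} $\cD$ consists of the ring of integers $\OL$ of a finite extension of $W(\F)[1/p]$, a finite set $S$ of finite places containing those above $p$ and those where $\rhobar$ ramifies, and, for each $v|p$, an inertial type $\tau_v$ and a Hodge type $\mathbf{v}_v$ with distinct weights at every embedding. Its \emph{height} is
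$$H(\cD)=k\cdot\prod_{v\in S}\mathbf{N}v\cdot\prod_{v|p}(\mathbf{N}v)^{a(\tau_v)},$$
where $k$ is the largest difference of two weights at one embedding, and $a$ is the exponent of the Artin conductor. Let $B$ be a complete Noetherian local $\OL$-algebra with the same residue field as $\OL$. A lift of $\rhobar$ to $B$ has \emph{type $\cD$} if it is unramified outside $S$ and, for each $v|p$, its restriction to $G_v$ is a $B$-point of Kisin's reduced, $\OL$-flat, potentially semi-stable lifting ring $R^{\Box,\tau_v,\mathbf{v}_v}$~\cite{Kisindef}. When $B=\OL/p^m$, the latter condition holds as soon as the local representation has a potentially semi-stable lift to $\OL$ of the given types.

\begin{theorem}\label{theorem:main}
Let $F^+$ be any totally real field, let $p>7$, and suppose that
\begin{enumerate}
\item $\Sym^2\rhobar|G_{F^+(\zeta_p)}$ is absolutely irreducible.
\item $\rhobar$ is even at some real place of $F^+$.
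\end{enumerate}
There is a constant $A$, depending only on $\rhobar$, with the following property. For every datum $\cD$ and every lift $\rho:G_{F^+}\rightarrow\GL_2(B)$ of type $\cD$,
$$p^mB=0\qquad\text{for all } m\ge H(\cD)^A.$$
\end{theorem}

The case $B=\OL$ is Theorem~1.2 of~\cite{Cal2} without its two local assumptions. The bound also allows us to weaken the hypothesis of finite ramification, which is not automatic~\cite{Rinf}.

\begin{corr}\label{corr:slow}
Let $p>7$, and let $\rho:G_{F^+}\rightarrow\GL_2(\OL)$ be continuous, and potentially semi-stable with distinct Hodge--Tate weights at all $v|p$. Suppose that $\Sym^2\rhobar|G_{F^+(\zeta_p)}$ is absolutely irreducible. Let $N_m$ be the product of the norms of the primes at which $\rho \bmod p^m$ ramifies. If
$$\liminf_{m\rightarrow\infty}\ \frac{\log N_m}{\log m}=0,$$
then $\rho$ is odd at every real place.
\end{corr}

Only the representation $\ad^0\rho$, with values in $\Or_3$, plays a role, and we shall prove a statement about $\Or_n$. Data and their heights are defined for $\rbar:G_{F^+}\rightarrow\Or_n(\F)$ as above. In the definition of a lift of type $\cD$, we now use the reduced $\OL$-flat quotient of the $\Or_n$-valued lifting ring whose $\Qbar_p$-points are the lifts of types $\tau_v$ and $\mathbf{v}_v$ which are potentially semi-stable if $n=3$, and potentially crystalline if $n\ne3$.

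\begin{theorem}\label{theorem:orth}
Let $p>2(n+1)$, and let $\rbar:G_{F^+}\rightarrow\Or_n(\F)$ be absolutely irreducible over $F^+(\zeta_p)$. Suppose that, for some complex conjugation $c$, the multiplicities of $+1$ and $-1$ as eigenvalues of $\rbar(c)$ differ by at least $2$. There is a constant $A$, depending only on $\rbar$, such that $p^mB=0$ whenever $\rbar$ has a lift to $\Or_n(B)$ of type $\cD$ and $m\ge H(\cD)^A$.
\end{theorem}

Following~\cite{Cal1,Cal2}, we regard $\rbar$ as a conjugate self-dual representation of a CM field. We cannot then appeal to results on complex conjugation in automorphic Galois representations, since a torsion representation need not come from any automorphic form. Instead, we write the conjugate self-dual deformation space as the fibre over the origin of a finite map to a formal polydisc. Duality acts on this map, and a count of dimensions shows that the map is \emph{ramified} along the whole self-dual locus. Thus the value of a discriminant at the origin vanishes in $B$. That value is a product of differences of Hecke eigenvalues, and its valuation can be bounded by the product formula.

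The last step requires that all the points of the deformation space, for all $\cD$, be automorphic over \emph{one} field. The shadow representations of~\cite{Cal2}, and their development in~\cite{CEG}, give potential automorphy over a field which depends on the lift. For this reason we first prove a connectedness theorem for local deformation rings (Theorem~\ref{theorem:local}), which supplies potential diagonalizability in regular weight. Earlier cases of that property are surveyed in~\cite{BLL}. For $\GL_2$, a different passage from potential modularity to modularity is given by Dieulefait~\cite{Dieulefait}.

Several other ideas are borrowed. The tensor product argument of \S\ref{section:aut} is due to Harris, in the form found in~\cite{BLGGT}. The deduction of finiteness in one weight from finiteness in others is the idea of Emerton, Gee, Pan and Zhu~\cite{EGPZ}, and the use of finiteness to produce lifts is that of Khare and Wintenberger~\cite{KW}. Bounding congruences by the archimedean size of Hecke eigenvalues is familiar from Diophantine applications such as~\cite{MP}. Khare~\cite{Khare} and Thorne~\cite{Thorne} use congruences modulo high powers of $p$ for a different purpose, namely to prove the modularity of odd representations.

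We do not remove Calegari's two global assumptions, and we do not know the optimal bound. It lies between a multiple of $\log H(\cD)$ and a power of $H(\cD)$; see \S\ref{section:remarks}.

\begin{remark}[Notation]
The cyclotomic character $\eps$ has Hodge--Tate weight $-1$, and $\val(p)=1$. \emph{Regular} means that the Hodge--Tate weights at each embedding are distinct. We write $N$ for the monodromy operator. The terms \emph{ordinary}, \emph{potentially diagonalizable}, \emph{adequate} and \emph{automorphic} are as in~\cite{BLGGT}. The coefficient field $E=\OL[1/p]$ is enlarged whenever convenient; this does not affect any of our statements.
\end{remark}

\section{Local Deformation Rings}

Let $K$ be a finite extension of $\Q_\ell$.

\begin{df}
For $p$-adic representations $V_0$, $V_1$ of $G_K$, we write $V_0\approx V_1$ if there are a finite extension $K'/K$, a smooth geometrically connected affinoid $\mathrm{Sp}(\cA)$ over $E$, and a continuous representation $G_{K'}\rightarrow\GL_n(\cA)$ having the restrictions of $V_0$ and $V_1$ among its specializations. If $\ell=p$, we require all specializations to be semi-stable with the same Hodge--Tate weights.
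\end{df}

\begin{lemma}\label{lemma:easy}
\begin{enumerate}
\item Suppose that $V_0\approx V_1$, and choose bases of stable lattices in both. Over any large enough extension of $K$, they lie on a common irreducible component of the lifting ring of the trivial representation. If $\ell=p$, this means the semi-stable lifting ring, or the crystalline one if all the specializations are crystalline.
\item Every unramified character $\chi$ satisfies $\chi\approx1$.
\item If $\ell\ne p$ and $V_0$, $V_1$ have conjugate monodromy operators, then $V_0\approx V_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that some $z\in\cA$ takes the value $i$ at the point giving $V_i$, and that the family gives the chosen basis of $V_0$. Up to a scalar, the change of basis needed for $V_1$ is a product of elementary matrices $e_{ij}(a)$. Conjugate the family by the product of the $e_{ij}(az)$. An open subgroup of $G_{K'}$ then maps to $1+pM_n(\cA^\circ)$. This gives a map from the lifting ring to the domain $\cA$, through which both points factor. For (2) and (3), enlarge $K$ until both representations and $\eps$ are trivial modulo $p$ and inertia acts unipotently. Choose bases in which the actions of inertia agree, again enlarging $K$ if need be. The relation between Frobenius and $N$ is linear in Frobenius, so we may interpolate Frobenius linearly over the closed unit disc.
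\end{proof}

From now on $\ell=p$. Given regular weights $\lambda_{\tau,1}<\dots<\lambda_{\tau,n}$ for $\tau:K\rightarrow E$, let $\overline\lambda_j$ be the average of $\lambda_{\tau,j}$ over $\tau$. We normalize the Newton number $t_N$ so that, for a crystalline character, it is the average of the Hodge--Tate weights.

\begin{theorem}\label{theorem:local}
Let $V_0$ and $V_1$ be semi-stable representations with the same regular weights and the same underlying $(\varphi,N)$-module $D$. Suppose that
\begin{equation}\label{eq:contact}
t_N(D')>\overline\lambda_1+\dots+\overline\lambda_j
\end{equation}
for every $(\varphi,N)$-submodule $D'$ of rank $j$ with $0<j<n$. Then $V_0\approx V_1$, by a family all of whose members have underlying $(\varphi,N)$-module $D$.
\end{theorem}

Let $C$ be the completion of $\overline K$, and let $X$ be the Fargues--Fontaine curve attached to $E$ and $C^\flat$. We use the following facts from~\cite{FF}. The curve $X$ is a Dedekind scheme with $H^0(X,\OL_X)=E$. The residue field $C_y$ of a closed point $y$ is an untilt of $C^\flat$; it is therefore algebraically closed, with the same residue field and value group as $\Qbar_p$. Vector bundles are direct sums of stable bundles, and $\OL_X$ is the only stable bundle of slope zero. A bundle with non-negative slopes has no $H^1$, and a bundle with a positive slope has infinite-dimensional $H^0$. Cohomology may be computed on the adic curve $X^{\mathrm{ad}}$~\cite{KL}.

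Put $Y=X\times_E\mathbf{P}^1$, a regular Noetherian scheme of dimension two. Let $z$ be the coordinate on $\mathbf{P}^1$, and let $Y_0$, $Y_1$ be the fibres $z=0$, $z=1$.

\begin{lemma}\label{lemma:surface}
\begin{enumerate}
\item Let $\cF$ be a vector bundle on $Y$ such that $\cP=\cF|Y_0\oplus\cF|Y_1$ has only positive slopes. Then $H^0(Y,\cF(e))\rightarrow H^0(X,\cP)$ is surjective for large $e$.
\item Let $\Omega\subset Y$ be an open set containing $Y_0$ and $Y_1$. There is a geometrically connected affinoid subdomain $U$ of the closed unit disc, containing $0$ and $1$, such that $X^{\mathrm{ad}}\times U\rightarrow Y$ factors through $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For large $e$, the direct images $\cG_e$ of $\cF(e)$ on $X$ are vector bundles, and multiplication by $z(z-1)$ gives exact sequences $0\rightarrow\cG_{e-2}\rightarrow\cG_e\rightarrow\cP\rightarrow0$. Let $\cG_e^+$ be the part of slope $\ge0$, and put $\cG_e^-=\cG_e/\cG_e^+$. The kernel of $\cG_{e-2}^-\rightarrow\cG_e^-$ has negative degree unless it is zero. The cokernel is a quotient of $\cP$, so it has positive degree unless it is zero. Hence $\deg\cG_e^-\ge\deg\cG_{e-2}^-$, with equality only if the map is an isomorphism. These degrees are integers $\le0$, so equality holds for large $e$. Then $0\rightarrow\cG^+_{e-2}\rightarrow\cG^+_e\rightarrow\cP\rightarrow0$ is exact, and $H^1(X,\cG_{e-2}^+)=0$.

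(2) We have $\mathrm{Pic}(Y)=\mathrm{Pic}(X)\times\mathbf{Z}$. The line bundle of a divisor which misses $Y_0$ therefore comes from $\mathbf{P}^1$. Since $H^0(X,\OL_X)=E$, so does the divisor. Thus $Y\smallsetminus\Omega$ consists of finitely many fibres $z=c$ with $c\in\mathbf{P}^1(\Qbar_p)$, and finitely many closed points $(y,c)$ with $c\in\mathbf{P}^1(C_y)$. In each case $c\ne0,1$. For each such $c$ with $|c|\le1$, put $\varrho=\min(|c|,|c-1|)$. Because $C_y$ has the same residue field and value group as $\Qbar_p$, there is an $a\in\Qbar_p$ with $|c-a|<\varrho$. Remove from the closed unit disc the open discs of radius $\varrho$ about the conjugates of $a$ over $E$. These discs contain neither $0$ nor $1$, and what remains is the required $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:local}]
After a Tate twist, all weights are $\le0$. Let $\cE$ be the $G_K$-equivariant bundle on $X$ attached to $D$ (\cite{FF}, Chapter~10). The points $x$ of $X$ above $\infty$ correspond to embeddings $E\rightarrow C$. Each determines an embedding $\tau:K\rightarrow E$, and we put
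$$\mu_{x,j}=-\lambda_{\tau,n+1-j},\qquad \Delta_j=\sum_x\mu_{x,j}[x].$$
The completion of $\cE$ above $\infty$ is $D_K\otimes_K\BdR$. A filtration with the given weights on $D_{K'}$, for a finite extension $K'/K$, defines the lattice $\mathrm{Fil}^0$ in this module, and hence a subsheaf of $\cE$ of degree zero. The filtration is admissible exactly when this subsheaf is trivial, and its sections are then the associated representation. In particular, we have subsheaves $V_i\otimes\OL_X\subset\cE$.

\emph{Step 1: flags at the end points.} Let $V$ be $V_0$ or $V_1$. At each $x$ there is a basis $v_1,\dots,v_n$ of $V\otimes_E\BdR$ such that the $t^{-\mu_{x,j}}v_j$ are a basis of $\cE$. The images of $v_j,\dots,v_n$ span a step $H_j$ of the Hodge--Tate filtration of $V\otimes_EC$. For $j<n$, let $W_j\subset V^\vee$ be the space of linear forms which extend to maps $\cE\rightarrow\OL_X(\Delta_j)$. It is stable under $G_K$ and annihilates $H_{j+1}$ at each $x$, so $\dim W_j\le j$. If equality held, $W_j^\perp$ would be a subrepresentation with weights $\lambda_{\tau,1},\dots,\lambda_{\tau,n-j}$, contrary to~\eqref{eq:contact}. Hence $\dim W_j<j$.

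Choose a full flag $(F_j)$ in $V$ in general position, so that $W_j\cap F_{j-1}^\perp=0$ and $(F_j\otimes C)\cap H_{j+1}=0$ at every $x$. Let $\cE_j$ be the saturation of $F_j\otimes\OL_X$ in $\cE$. By adding to each $v_j$ a combination of the $v_l$ with $l>j$, we may assume that $v_1,\dots,v_j$ span $F_j\otimes\BdR$. Therefore
\begin{equation}\label{eq:flag}
\cE_j/\cE_{j-1}\simeq\OL_X(\Delta_j),\qquad V\otimes\OL_X=\sum_j\cE_j(-\Delta_j).
\end{equation}
For $j<n$, the bundle $(\cE/\cE_{j-1})(-\Delta_j)$ has only positive slopes. Indeed, its slopes are non-negative by~\eqref{eq:flag}. A non-zero map from it to $\OL_X$ would give a map $\cE\rightarrow\OL_X(\Delta_j)$ carrying $V\otimes\OL_X$ into $\OL_X$, that is, a non-zero element of $W_j\cap F_{j-1}^\perp$.

\emph{Step 2: interpolation.} We claim that on some open $\Omega\subset X\times\mathbf{A}^1$ containing $Y_0$ and $Y_1$, the pullback of $\cE$ has a flag of subbundles $\cE_j$ with graded pieces $\OL(\Delta_j)$ which restricts to the two flags of Step~1. Suppose that $\cE_{j-1}$ has been found, and that $j<n$. Extend $(\cE/\cE_{j-1})(-\Delta_j)$ to a reflexive sheaf $\cF$ on $Y$; it is a vector bundle. On $Y_0$ and $Y_1$, the next step of the flag is given by a nowhere vanishing section of $\cF$. By Lemma~\ref{lemma:surface}(1), both are restrictions of one section of some $\cF(e)$. Delete its zero locus from $\Omega$, and use it to define $\cE_j$. The last graded piece is identified by taking determinants.

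Put $\cV=\sum_j\cE_j(-\Delta_j)$. This subsheaf of $\cE|\Omega$ is an iterated extension of $n$ trivial line bundles, and it restricts to $V_i\otimes\OL_X$ on $Y_i$.

\emph{Step 3: a surjection of Banach modules.} Fix $s>\max\mu_{x,j}$ and a basis $e_1,\dots,e_n$ of $D_K$. Let $\mathbf{D}=D_K\otimes_K\BdR/t^s$, and let $L\subset\mathbf{D}$ be the $G_K$-stable submodule generated at each $x$ by the $t^{\mu_{x,j}}e_j$. The image of $V_i\otimes\OL_X$ in $\mathbf{D}$ is $g_iL$, where $g_i\in\GL_n(K\otimes E)$ describes the Hodge filtration of $V_i$.

The fibres of $\Omega$ over the points $x$ are spectra of principal ideal domains. So the flag $(\cE_j)$ has an adapted basis over the subscheme $t^s=0$ of $\Omega$, and $\cV/t^s\cE=gL$ for an invertible matrix $g$ of functions on that subscheme. The matrices $h_i=g(i)^{-1}g_i$ preserve $L$. Replace $g$ by $g\cdot((1-z)h_0+zh_1)$, and delete from $\Omega$ the finitely many points where this is not invertible. Now $g(i)=g_i$ for $i=0,1$.

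Choose $U=\mathrm{Sp}(\cA)$ by Lemma~\ref{lemma:surface}(2). The entries of $g$ give elements of $(\BdR/t^s)\hot_{\Q_p}\cA$. Compute cohomology on $X^{\mathrm{ad}}\times U$ using a cover of $X^{\mathrm{ad}}$ by two affinoids. The functor $\hot_E\cA$ is exact on Banach spaces. Hence the structure sheaf has $H^0=\cA$ and $H^1=0$, and $\cE$ has sections $H^0(X,\cE)\hot\cA$. It follows that $H^0(\cV)$ is free of rank $n$ over $\cA$ and that $H^1(\cV)=0$. In other words,
$$\alpha_g:H^0(X,\cE)\hot\cA\longrightarrow(\mathbf{D}/L)\hot\cA,\qquad \xi\longmapsto g^{-1}\xi,$$
is surjective, with kernel free of rank $n$. The target has an orthonormal basis, so $\alpha_g$ has a continuous $\cA$-linear section $\beta$.

\emph{Step 4: descent to a finite extension.} By a theorem of Colmez~\cite{Colmez}, $\overline K$ is dense in the Banach algebra $\BdR/t^s$. So $g$ is a limit of matrices $g'\in\GL_n(K'\otimes_{\Q_p}\cA)$, where $K'$ runs over finite extensions of $K$. Adding a small linear function of $z$, we may assume that $g'(i)=g_i$. If $g'$ is close enough to $g$, then $\alpha_{g'}\beta$ is invertible. Thus $\alpha_{g'}$ is a split surjection, and its kernel $\mathbf{V}$ is isomorphic to the cokernel of $\beta$, which is free of rank $n$. The map $\alpha_{g'}$ commutes with $G_{K'}$, so $\mathbf{V}$ is a continuous representation of $G_{K'}$ over $\cA$.

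At a point $a$ of $U$, the matrix $g'(a)$ defines a filtration on $D_{K'}$ with the given weights. The fibre of $\mathbf{V}$ at $a$ is the space of sections of the corresponding bundle of degree zero. This space is finite-dimensional, so the bundle has no positive slope and is trivial. Hence the filtration is admissible, and the fibre is the semi-stable representation attached to it. For $a=0,1$ we recover $V_0$ and $V_1$.
\end{proof}

\begin{corr}\label{corr:local}
\begin{enumerate}
\item Every regular potentially crystalline representation of $G_K$ is potentially diagonalizable.
\item If $V_0$ and $V_1$ are semi-stable of dimension three, with the same regular weights and with $N$ of rank two, then $V_0\approx V_1$.
\end{enumerate}
\end{corr}

\begin{proof}
(1) We may assume that the representation $V_0$ is crystalline. By~\cite{BLGGT}, \S1.4, potential diagonalizability is independent of the lattice, and it holds for a representation if it holds for the graded pieces of an invariant filtration. So we may assume that $V_0$ is absolutely irreducible. Then~\eqref{eq:contact} holds, since otherwise $D'$ would be an admissible subobject.

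Choose a full $\varphi$-stable flag in $D$, and let $\nu_1,\dots,\nu_n$ be the slopes of its graded pieces. The Newton polygon lies above the Hodge polygon, so $(\nu_j)$ is a rational convex combination of permutations of $(\overline\lambda_j)$. After extending $K$ to clear denominators, there are permutations $w_\tau$ such that $\nu_j$ is the average of the $\lambda_{\tau,w_\tau(j)}$. Give the $j$th vector of a basis adapted to the flag the weight $\lambda_{\tau,w_\tau(j)}$ at $\tau$. This makes $D$ an iterated extension of admissible objects of rank one. The corresponding crystalline representation $V_1$ is triangular, hence potentially diagonalizable. Now apply Theorem~\ref{theorem:local} and Lemma~\ref{lemma:easy}(1).

(2) The slopes are $\nu,\nu+1,\nu+2$, where $3\nu+3=\sum\overline\lambda_j$, and the two $(\varphi,N)$-modules differ by an unramified twist. Such a twist can be absorbed into any family, as in Lemma~\ref{lemma:easy}(2), so we may assume that they are equal. Put $a=\overline\lambda_2-\overline\lambda_1\ge1$ and $b=\overline\lambda_3-\overline\lambda_2\ge1$. For the two proper submodules, \eqref{eq:contact} reads $2a+b>3$ and $a+2b>3$. So Theorem~\ref{theorem:local} applies unless $a=b=1$.

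In that case, after a common twist, both representations are upper triangular with diagonal $(\eps^2,\eps,1)$. Interpolate the two cocycles just above the diagonal linearly in $z$. Since $H^2(G_K,E(2))=0$, there is a corner entry, quadratic in $z$, completing them to a representation. Adding a linear family of cocycles corrects it at $z=0$ and $z=1$. Every representation of this shape is semi-stable~\cite{PR}.
\end{proof}

\section{Automorphy over a fixed field}\label{section:aut}

Let $F/F^+$ be a quadratic CM extension with character $\delta$. Let $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of~\cite{CHT}, \S2.1. We call a homomorphism $G_{F^+}\rightarrow\cG_n$ \emph{polarized} if it has multiplier $\delta$ and the inverse image of the identity component is $G_F$. It then restricts to a representation $r$ of $G_F$ with $r^c\simeq r^\vee$, which is totally odd in the sense of~\cite{BLGGT}. In this section $\rbar$ is polarized over $\F$, and we assume:
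\begin{itemize}
\item[$(*)$] $p>2(n+1)$, $\zeta_p\notin F$, the places above $p$ split in $F/F^+$, and $\rbar|G_{F(\zeta_p)}$ is absolutely irreducible.
\end{itemize}
All lifts are polarized and finitely ramified. We quote the following results.
\begin{itemize}
\item[(A)] There is a Galois CM extension $F'/F$, linearly disjoint from any given finite extension, over which $\rbar$ is ordinarily automorphic (\cite{BLGGT}, Proposition~3.3.1).
\item[(B)] If $\rbar$ is ordinarily automorphic, then a regular lift is automorphic if it is ordinary at all $v|p$, or potentially diagonalizable at all $v|p$ (\cite{BLGGT}, Theorems~2.4.1 and~4.2.1).
\item[(C)] Suppose that $\rbar$ is ordinarily automorphic and that the places of $S$ split in $F$. Choose a component of the lifting ring at each $v\in S$, taken to be a potentially diagonalizable component of a regular crystalline ring if $v|p$. The resulting global deformation ring is finite over $\OL$ (\cite{BLGGT}, Theorems~4.4.1 and~2.3.2).
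\item[(D)] An automorphic polarized representation is pure at every finite place~\cite{Caraiani}. Local representations which are pure up to twist are smooth points of their lifting rings, semi-stable ones being understood above $p$ (\cite{Allen}, \S1.2).
\item[(E)] Let $r$ and $r'$ be regular polarized representations of odd dimension with the same reduction, adequate over $F(\zeta_p)$. If $r'$ is automorphic, and $r$ and $r'$ lie on a common component of the lifting ring at each finite place (semi-stable above $p$), then $r$ is automorphic (\cite{Cal2}, Theorem~7.1, together with (D)).
\item[(F)] If a lift $r$ becomes automorphic over a CM extension for which $(*)$ still holds, then $H^1_g(F^+,\ad\,r)=0$ (\cite{Allen}, Theorem~A).
\end{itemize}

Let $S$ be a finite set of finite places of $F^+$, containing those above $p$ and those ramified in $F$ or in $\rbar$. For $v\in S$, let $R_v$ be the reduced quotient given by a non-empty union of components of the lifting ring if $v\nmid p$, or of a regular potentially semi-stable lifting ring if $v|p$. The lifting rings at $v\nmid p$ are reduced and $\OL$-flat, for $\cG_n$ and for $\Or_n$ alike~\cite{DHKM}. Put $d=[F^+:\Q]$. By~\cite{Kisindef} and~\cite{BG}, \S3.3, the completed tensor product $R^{\mathrm{loc}}$ of the $R_v$ is reduced, $\OL$-flat, and equidimensional of dimension $1+n^2|S|+dn(n-1)/2$.

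Let $R$ be the ring of deformations of $\rbar$ unramified outside $S$ with these local conditions, and let $R^\Box$ be its analogue framed at the places of $S$. For a direct summand $W$ of $\ad\,\rbar$, write $h^i(W)$ for the dimension of the $i$th cohomology group of the fibre of
$$R\Gamma(G_{F^+,S},W)\longrightarrow\bigoplus_{v\in S}R\Gamma(G_v,W).$$
By $(*)$ and duality we have $h^0=h^3=0$. The local and global Euler characteristic formulas then give
\begin{equation}\label{eq:euler}
h^2(W)-h^1(W)=\sum_{v|\infty}\dim W^{c_v}.
\end{equation}
For $W=\ad\,\rbar$, the first cohomology group is the tangent space of $R^\Box$ relative to $R^{\mathrm{loc}}$, and the second contains the obstructions (\cite{CHT}, \S2.2; \cite{BG}, \S4.2). Thus
\begin{equation}\label{eq:pres}
R[[y_1,\dots,y_{n^2|S|}]]=R^\Box=\bR/(f_1,\dots,f_{h^2}),\qquad \bR=R^{\mathrm{loc}}[[x_1,\dots,x_{h^1}]],
\end{equation}
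where we allow some $f_i$ to be zero. Lift the $y_i$ to $\bR$, and regard $\bR$ as an algebra over a power series ring $\Lambda=\OL[[f,y]]$ with augmentation ideal $\mathfrak{a}$. Then $R=\bR/\mathfrak{a}\bR$. Since $\dim(\ad\,\rbar)^{c_v}=n(n-1)/2$, we have $\dim\Lambda=\dim\bR$.

\begin{prop}\label{prop:finite}
The ring $R$ is finite over $\OL$, and $\bR$ is finite and torsion free over $\Lambda$. In particular, $R$ has a $\Qbar_p$-point.
\end{prop}

\begin{proof}
The later assertions follow from the first, because $\bR$ is reduced and equidimensional of the same dimension as $\Lambda$. For the first, (A) and Lemma~1.2.3 of~\cite{BLGGT} allow us to assume that $\rbar$ is ordinarily automorphic and that $S$ splits in $F$.

The special fibre of a regular potentially semi-stable, or crystalline, Emerton--Gee stack is topologically a union of components of the reduced Emerton--Gee stack (\cite{EG}, Theorem~8.1.4). Every mod-$p$ representation has a regular crystalline lift (\cite{EG}, Theorem~6.4.4). Applying this to a point which lies on just one component, we see that each component occurs for some regular crystalline type. Passing to versal rings, $\mathrm{Spec}(R_v/p)$ is covered, for $v|p$, by finitely many regular crystalline lifting spaces.

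By Corollary~\ref{corr:local}(1), all components of these spaces are potentially diagonalizable. So if $\mathfrak{p}$ is a prime of $R$ containing $p$, then $R/\mathfrak{p}$ is a quotient of a ring as in (C). Hence $R/p$ is Artinian.
\end{proof}

When $n=3$, we call a component of a local lifting ring \emph{Steinberg} if it contains a point where $N$ has rank two. This condition on $N$ is open. So, after a finite extension with residue field of order $q$, every point of such a component has Frobenius eigenvalues of the form $\alpha,q\alpha,q^2\alpha$. A pure point on it therefore has $N$ of rank two.

\begin{prop}\label{prop:aut}
Suppose that $\rbar$ is ordinarily automorphic, and let $r$ be a regular potentially semi-stable lift of $\rbar$. Then $r$ is automorphic in each of the following cases.
\begin{enumerate}
\item $r$ is potentially crystalline at all $v|p$.
\item $n=3$, the field cut out by $\ad\,\rbar|G_F$ does not contain $\zeta_p$, and at each finite place either $N=0$ or $r$ lies on a Steinberg component.
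\end{enumerate}
\end{prop}

\begin{proof}
Case (1) follows from (B) and Corollary~\ref{corr:local}(1). In case (2) we may make solvable CM base changes which preserve the image of $\rbar\oplus\omega$ (\cite{BLGGT}, Lemma~2.2.2). Let $S$ consist of the set $S_p$ of places of $F^+$ above $p$ together with the places where $r$ ramifies, and let $\Sigma\subset S$ be the set where $N\ne0$. We arrange that $F/F^+$ is unramified at all finite places and split at $S$, and we choose a place of $F$ over each $v\in S$. We also arrange that, for $v\in S$, the representation $r|G_v$ is semi-stable, $\rbar$ and $\omega$ are trivial on $G_v$, and $\zeta_3\in F_v$. \emph{After} this, we make a cyclic cubic base change which is totally ramified at $S_p$.

\emph{A lift of weight zero.} For $v\in\Sigma\cup S_p$, let $T_v$ be the extension of $1$ by $\eps$ given by the Kummer class of the $p$th power of a uniformizer. Then $\ad^0T_v$ lifts the trivial representation and lies on a Steinberg component. By Proposition~\ref{prop:finite}, $\rbar$ has a lift $r_1$ which lies on these components and is unramified elsewhere. Above $p$, its slopes and its weights are both $-1,0,1$, so it is ordinary. By (B) and (D), it comes from a conjugate self-dual cuspidal representation $\pi_1$ of weight zero, which is an unramified twist of the Steinberg representation at each place of $\Sigma\cup S_p$.

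\emph{Change of weight.} Let $G/F^+$ be a unitary group in three variables which is compact at infinity, is the unit group of a division algebra $\mathsf{D}_v$ at $v\in\Sigma\cup S_p$, and is quasi-split elsewhere. Base change and descent between $G$ and $\GL_3/F$ are known (\cite{Rogawski}, \S14.6; \cite{Labesse}, \S5), and $\pi_1$ descends to $G$. Choose a split place $u\notin S$ where $\rbar(\mathrm{Frob}_u)$ is scalar and $\mathbf{N}u\not\equiv1\bmod p$. Every lift of $\rbar|G_u$ is unramified. Take the level to be $\OL_{\mathsf{D}_v}^\times$ at $v\in\Sigma$, to be $1+\mathfrak{m}_{\mathsf{D}_v}$ at $v\in S_p\smallsetminus\Sigma$, to be torsion free at $u$, and to be hyperspecial elsewhere. Algebraic modular forms of this level are then an exact functor of the coefficient module.

Choose coefficients as follows. At $v\in S_p\cap\Sigma$, use the algebraic representation corresponding to the weights of $r$. At $v\in S_p\smallsetminus\Sigma$, use an algebraic representation whose weights have gaps larger than all differences of weights of $r$, twisted by a non-trivial character of $(1+\mathfrak{m}_{\mathsf{D}_v})/(1+\mathfrak{m}_{\mathsf{D}_v}^2)$.

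The reduction of this module has a trivial constituent. This is clear at $v\in S_p\smallsetminus\Sigma$, where the group is pro-$p$. At $v\in S_p\cap\Sigma$, only the action of the multiplicative group of the residue field of $\mathsf{D}_v$ matters. Each embedding $\tau$ of the completion before the cubic base change gives three embeddings with the same highest weight $\xi_\tau$ and the same reduction $\overline\tau$. Choose the three cyclic permutations of $\xi_\tau$ as weights in these three factors. The resulting character is $\prod_\tau\overline\tau^{\,\xi_{\tau,1}+\xi_{\tau,2}+\xi_{\tau,3}}$ composed with the norm. It is trivial, because $\det r$ was already crystalline and residually trivial before the cubic base change.

By exactness, $\rbar$ has an automorphic lift $r_2$ with these coefficients. It is cuspidal because $\rbar$ is irreducible, and it is unramified outside $\Sigma\cup S_p$. At $\Sigma$ it is Steinberg. At $S_p\smallsetminus\Sigma$ it is supercuspidal, because our character does not factor through the reduced norm; so there it is potentially crystalline.

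\emph{Local comparison.} Let $v\in\Sigma$, and choose a point $V$ with $N$ of rank two on a Steinberg component through $r|G_v$. By Corollary~\ref{corr:local}(2) and Lemma~\ref{lemma:easy}(3), we have $V\approx r_2|G_v$. By (D), $V$ lies on a unique component over every finite extension. After a further solvable base change we may therefore assume the following.
\begin{itemize}
\item At every finite $v\notin S_p\smallsetminus\Sigma$, the representations $r$ and $r_2$ lie on a common component.
\item At $v\in S_p\smallsetminus\Sigma$, they lie on the same crystalline components as sums of residually trivial characters $\bigoplus_i\psi_{v,i}$ and $\bigoplus_i\psi'_{v,i}$ respectively.
\end{itemize}
For $v\in S_p\cap\Sigma$, put $\psi_{v,i}=\psi'_{v,i}=\eps^{iM}$ with $M$ large.

\emph{The tensor product.} We now follow the proof of Proposition~4.1.1 of~\cite{BLGGT}. Let $L/F$ be a cyclic cubic CM extension, split above $S$ and linearly disjoint from the field cut out by $\rbar\oplus\omega$. By Lemma~A.2.5 of~\cite{BLGGT}, there are conjugate self-dual characters $\chi$, $\chi'$ of $G_L$ with the same reduction, which agree on inertia with $\psi_{v,i}$, $\psi'_{v,i}$ at the $i$th place above $v\in S_p$. We may also require that, above some place of $F$ which splits in $L$ and where $\rbar\oplus\omega$ is unramified, $\overline\chi$ ramifies at exactly one place. Consider
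$$r\otimes\Ind_L^F\chi'\qquad\text{and}\qquad r_2\otimes\Ind_L^F\chi.$$
These are regular and polarized of dimension nine, and have the same reduction. The reduction is irreducible over $F(\zeta_p)$, by the ramification of $\overline\chi$. The subgroup generated by elements of $p$-power order has constituents of dimension at most three, so the image is adequate (\cite{BLGGT}, Proposition~2.1.2). The second representation is automorphic by automorphic induction.

After a last solvable base change preserving the residual image, the two representations lie on a common component at every place. At $v\in S_p\smallsetminus\Sigma$ it is the crystalline component of $\bigoplus_{i,j}\psi_{v,i}\psi'_{v,j}$. Elsewhere we use the first item above and Lemma~\ref{lemma:easy}. By (E), $r\otimes\Ind\chi'=\Ind(r|G_L\otimes\chi')$ is automorphic. By Lemmas~2.2.1, 2.2.2 and~2.2.4 of~\cite{BLGGT}, so is $r$.
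\end{proof}

\section{The proof of Theorem~\ref{theorem:orth}}

Enlarging $\F$, we may assume that $\Or_n=\{g: g\,{}^tg=1\}$. Choose a quadratic CM extension $F/F^+$ which is split above $p$ and linearly disjoint from the field cut out by $\rbar\oplus\omega$. An $\Or_n$-valued representation $r$ defines a polarized one, sending $\gamma$ to $(r(\gamma),1)$ if $\gamma\in G_F$ and to $(r(\gamma),1)\jmath$ otherwise. We use the same letter for both. Then $\rbar$ satisfies $(*)$.

Fix $F'/F$ as in (A), linearly disjoint from the field cut out by $\rbar\oplus\omega$. If $n=3$, some complex conjugation is scalar under $\rbar$ and has $\omega(c)=-1$. So the condition on $\zeta_p$ in Proposition~\ref{prop:aut}(2) holds over $F'$. These choices depend only on $\rbar$. We call a quantity \emph{small} if it is at most $H(\cD)^A$ for some $A$ depending only on $\rbar$. Since $H(\cD)\ge2$, constants are small, as are sums and products of a fixed number of small quantities.

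Let $r_B:G_{F^+}\rightarrow\Or_n(B)$ be a lift of type $\cD$. Add to $S$ the places which ramify in $F$. For $v\in S$, start from the $\cG_n$-valued lifting ring if $v\nmid p$, and from its potentially semi-stable quotient of types $\tau_v$, $\mathbf{v}_v$ if $v|p$. Define $R_v$ as follows.
\begin{itemize}
\item If $n\ne3$, take the whole ring for $v\nmid p$, and the potentially crystalline quotient for $v|p$.
\item If $n=3$, take the union of the Steinberg components and the locus $N=0$. The latter is itself a union of components (\cite{Kisindef}; \cite{BG}, \S3.3).
\end{itemize}
Let $R_v^{\Or}$ be the $\Or_n$-valued lifting ring if $v\nmid p$, and the quotient of it in the definition of type $\cD$ if $v|p$. These rings are reduced and flat, and every non-zero nilpotent element of $\mathfrak{so}_3$ has rank two. So there are natural maps $R_v\rightarrow R_v^{\Or}$. We obtain rings $R$, $\bR$, $\Lambda$ as in \S\ref{section:aut}, and $r_B$ gives a map $R\rightarrow B$.

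\begin{lemma}\label{lemma:sep}
The algebra $R[1/p]$ is \'etale over $E$ of small degree $D$. After an unramified extension of $\OL$, there is a $\theta\in R$ whose values $\theta_1,\dots,\theta_D$ at the $\Qbar_p$-points of $R$ are distinct, and for which $\sum_{i\ne j}\val(\theta_i-\theta_j)$ is small.
\end{lemma}

\begin{proof}
Let $r_1,\dots,r_D$ be the $\Qbar_p$-points of the finite $\OL$-algebra $R$. By Proposition~\ref{prop:aut}, each $r_i|G_{F'}$ is attached to a regular algebraic cuspidal representation $\pi_i$ of $\GL_n/F'$. By (F), the tangent space of $R[1/p]$ at $r_i$ is zero, so this algebra is \'etale.

\emph{Counting.} The Hodge--Tate weights of $r_i$ are symmetric about zero, so they have absolute value at most $k$. At places not above $p$, wild inertia has the same image under $r_i$ as under $\rbar$. At places above $p$, the inertial type is $\tau_v$. By local--global compatibility, all the $\pi_i$ have fixed vectors under one principal congruence subgroup of small index, with level supported above $S$. So they contribute to the cohomology of one locally symmetric space for $\GL_n/F'$, with coefficients in an algebraic local system of small rank (\cite{Clozel}, \S3.5). This space is a cover, of small degree, of a fixed space with the homotopy type of a finite complex. Hence its cohomology has small dimension, and the number of distinct $\pi_i$ is small.

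The ring $R$ is topologically generated by traces of elements of $G_F$ (\cite{CHT}, Lemma~2.1.12). Moreover $r_i|G_{F'}$ is irreducible, so it determines $r_i|G_F$ up to a character of $\mathrm{Gal}(F'/F)$. Thus $D$ is small.

\emph{Heights.} Let $\mathfrak{q}$ be a prime of $F$ not above $S$, and let $a_{\mathfrak{q}}\in R$ be the trace of $\mathrm{Frob}_{\mathfrak{q}}$. The local system has a lattice over the integers of a fixed number field. There is a constant $c$ such that the standard Hecke operators above $\mathfrak{q}$, multiplied by $(\mathbf{N}\mathfrak{q})^{ck}$, act on its integral cohomology. So the eigenvalues of $r_i(\mathrm{Frob}_{\mathfrak{q}})$ are algebraic numbers of small degree which become integral after multiplication by $(\mathbf{N}\mathfrak{q})^{ck}$. By purity, all their conjugates have absolute value one. Taking the norm to $\Q$ of $(\mathbf{N}\mathfrak{q})^{ck}(a_{\mathfrak{q}}(r_i)-a_{\mathfrak{q}}(r_j))$, we find a small quantity $M$, independent of $\mathfrak{q}$, such that
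\begin{equation}\label{eq:liouville}
a_{\mathfrak{q}}(r_i)\ne a_{\mathfrak{q}}(r_j)\quad\Longrightarrow\quad\val\big(a_{\mathfrak{q}}(r_i)-a_{\mathfrak{q}}(r_j)\big)\le M\log\mathbf{N}\mathfrak{q}.
\end{equation}

\emph{Generators.} We claim that the $a_{\mathfrak{q}}$ with $\mathbf{N}\mathfrak{q}$ small already generate $R$. It suffices to prove this for the ring, over $W(\F)$, of all polarized deformations unramified outside $S$. So we must show that, for each non-trivial deformation $r$ to the dual numbers $\F[\varepsilon]$, one of these traces lies outside $\F$.

Some element of $G_F$ has trace outside $\F$, as the traces generate the ring. Put $b=[F:\Q]+1$. To the field cut out by $r$, adjoin all $b$th roots of the product of the rational primes below $S$. The result is a Galois extension of $F$ which is ramified at every prime above $S$. Its degree is bounded in terms of $\rbar$, and it is unramified over $\Q$ outside the primes below $S$ and a fixed finite set. So its discriminant is small. By Theorem~1.1 of~\cite{LMO}, each conjugacy class in its Galois group contains the Frobenius of an unramified prime whose norm is at most an absolute power of the discriminant. This proves the claim.

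For $i\ne j$, one of these generators therefore distinguishes $r_i$ from $r_j$, and by~\eqref{eq:liouville} the valuation of the difference is small. Let $\theta$ be an $\OL$-linear combination of the generators. Once the residue field is large enough, we may choose its coefficients so that, for every $i\ne j$, $\val(\theta_i-\theta_j)$ is the minimum of the corresponding valuations for the generators. There are fewer than $D^2$ pairs, and the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:disc}
There is an element $\Delta\in\Lambda$ such that $\bR[1/\Delta]$ is \'etale over $\Lambda$ and $\Delta\equiv\prod_{i\ne j}(\theta_i-\theta_j)\bmod\mathfrak{a}$.
\end{lemma}

\begin{proof}
Lift $\theta$ to $\bR$, and let $P$ be its minimal polynomial over the fraction field of $\Lambda$. As $\Lambda$ is normal and $\bR$ is finite and torsion free, $P$ has coefficients in $\Lambda$, and $P(\theta)=0$ in $\bR$. The $\theta_i$ are roots of $P\bmod\mathfrak{a}$, so $\deg P\ge D$. By Nakayama's lemma at the prime $\mathfrak{a}$, the rank of $\bR$ over $\Lambda$ is at most $\dim_ER[1/p]=D$.

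So the degree and the rank both equal $D$, and $P\equiv\prod_i(T-\theta_i)\bmod\mathfrak{a}$. Let $\Delta$ be the discriminant of $P$, up to sign. The subring $\Lambda[1/\Delta][\theta]$ of $\bR[1/\Delta]$ is \'etale over $\Lambda$, hence normal, and it has the same total ring of fractions. The two rings are therefore equal.
\end{proof}

It remains to show that $\Delta$ maps to zero in $B$. Let $\sigma$ be conjugation by $\jmath$ on $\cG_n$. It acts on $\GL_n$ by $g\mapsto{}^tg^{-1}$, and the lifts of $\rbar$ fixed by $\sigma$, whether local or global, are exactly the orthogonal ones. The types $\tau_v$ and $\mathbf{v}_v$ are self-dual because $R_v^{\Or}\ne0$. So $\sigma$ acts as an involution on $R_v$, $R$ and $R^\Box$. It acts on $\ad\,\rbar$ with fixed space $\mathfrak{so}_n$, on which $G_{F^+}$ acts by the adjoint action of the orthogonal representation $\rbar$.

Since $p$ is odd and the tangent and obstruction maps are functorial, we may choose the presentation~\eqref{eq:pres} to be equivariant, with all of the $x_i$, $f_i$, $y_i$ eigenvectors for $\sigma$. The numbers of invariant ones among them are respectively
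$$h^1(\mathfrak{so}_n),\qquad h^2(\mathfrak{so}_n),\qquad |S|\dim\mathfrak{so}_n.$$
We apply Lemma~\ref{lemma:disc} to such a presentation.

\begin{lemma}\label{lemma:ram}
The element $\Delta$ vanishes at every $\Qbar_p$-point of $\bR$ fixed by $\sigma$.
\end{lemma}

\begin{proof}
Suppose that $\Delta$ is non-zero at such a point. Then the completed local rings of $\bR[1/p]$ at this point and of $\Lambda[1/p]$ at its image are equivariantly isomorphic, after enlarging $E$. So the two fixed loci have the same dimension there.

The fixed locus in $\mathrm{Spec}\,\Lambda[1/p]$ is smooth of dimension $h^2(\mathfrak{so}_n)+|S|\dim\mathfrak{so}_n$. The fixed points of $\mathrm{Spec}\,R_v[1/p]$ are the points of $R_v^{\Or}[1/p]$. Let $e=\binom n2-\lfloor n^2/4\rfloor$ be the dimension of the flag variety of $\mathrm{SO}_n$. By~\cite{BG}, \S3.3, the dimension of $R_v^{\Or}[1/p]$ is $\dim\mathfrak{so}_n$ if $v\nmid p$, and $\dim\mathfrak{so}_n+e[F_v^+:\Q_p]$ if $v|p$. So the fixed locus in $\mathrm{Spec}\,\bR[1/p]$ has dimension $h^1(\mathfrak{so}_n)+|S|\dim\mathfrak{so}_n+de$.

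If the eigenvalues $\pm1$ of $\rbar(c_v)$ have multiplicities $a_v$ and $b_v$, then $\dim\mathfrak{so}_n^{c_v}=\binom n2-a_vb_v$. By~\eqref{eq:euler}, the first dimension exceeds the second by
$$\sum_{v|\infty}\big(\lfloor n^2/4\rfloor-a_vb_v\big).$$
Every term is non-negative, and a term is positive when $|a_v-b_v|\ge2$. This is a contradiction.
\end{proof}

Consider the composite $\bR\rightarrow R\rightarrow B$, which kills $\mathfrak{a}$. It is $\sigma$-invariant, because $r_B$ is orthogonal. So it kills the anti-invariant $x_i$, and the local lifts that it defines are orthogonal. Each of these lifts is conjugate to $r_B|G_v$ by a matrix $g\equiv1\bmod\mathfrak{m}_B$. The orthogonal matrix $g({}^tgg)^{-1/2}$ effects the same conjugation, so these lifts are $B$-points of the rings $R_v^{\Or}$. Our map therefore factors through the power series ring, in the invariant $x_i$, over $\widehat\bigotimes_vR_v^{\Or}$.

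That ring is reduced and $\OL$-flat, and its $\Qbar_p$-points give points of $\bR$ fixed by $\sigma$. By Lemma~\ref{lemma:ram}, $\Delta$ maps to zero in it, and hence in $B$. In other words, the non-zero element $\prod_{i\ne j}(\theta_i-\theta_j)$ of $\OL$ kills $B$. Its valuation is small by Lemma~\ref{lemma:sep}. This proves Theorem~\ref{theorem:orth}.\qed

\section{Applications to two-dimensional representations}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The trace form makes $\rbar=\ad^0\rhobar$ orthogonal, and $\rbar(c)=1$ at an even place. So Theorem~\ref{theorem:orth} applies with $n=3$. Suppose that $\rho$ has type $\cD$. As Kisin's rings are reduced and flat, $\ad^0\rho$ has type $\cD'$, where $\cD'$ is formed from $\ad^0\tau_v$ and $\ad^0\mathbf{v}_v$. The new weights have the form $(-j,0,j)$ with $0<j\le k$, and $a(\ad^0\tau_v)\le3a(\tau_v)$. Hence $H(\cD')\le2H(\cD)^3$.
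\end{proof}

\begin{proof}[Proof of Corollary~\ref{corr:slow}]
The representation $\rho\bmod p^m$ has type $\cD_m$ with $H(\cD_m)\le cN_m$, where $c$ is independent of $m$. If $\rho$ is even at some place, then so is $\rhobar$. Since $p^{m-1}\ne0$ in $\OL/p^m$, Theorem~\ref{theorem:main} gives $m-1<(cN_m)^A$ for every $m$. So the lower limit in question is at least $1/A$.
\end{proof}

Calegari shows in \S5 of~\cite{Cal2} that the deformation spaces of such $\rhobar$ can have large dimension and yet no geometric points. The second part of the following corollary bounds from below their distance from each regular potentially semi-stable locus.

\begin{corr}
Let $\rhobar$ and $A$ be as in Theorem~\ref{theorem:main}, let $\cD$ be a datum, and let $m\ge H(\cD)^A$.
\begin{enumerate}
\item The universal ring for deformations of type $\cD$ with a fixed determinant has finite cardinality, and is killed by $p^m$.
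\item Let $\rho:G_{F^+,S}\rightarrow\GL_2(\OL)$ be any lift of $\rhobar$, with no condition at $p$. There is a place $v|p$ at which $\rho|G_v$ is not congruent modulo $p^m$ to any potentially semi-stable representation of types $\tau_v$ and $\mathbf{v}_v$.
\end{enumerate}
\end{corr}

\begin{proof}
The map from $R$ to the ring in (1) is surjective, as one checks on tangent spaces using that $\ad^0\rhobar\simeq\mathfrak{so}_3$ is a direct summand of $\ad\,\rbar$. So that ring is finite over $\OL$ by Proposition~\ref{prop:finite}. The rest is Theorem~\ref{theorem:main}, applied in (2) with $B=\OL/p^m$ after increasing $A$ by one, which we may suppose to have been done from the outset.
\end{proof}

\section{Some remarks on the size of the bound}\label{section:remarks}

The exponent $m$ in Theorem~\ref{theorem:main} cannot be bounded independently of $\cD$. This is a consequence of the usual construction of Taylor--Wiles primes, which makes no use of oddness.

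\begin{prop}\label{prop:lower}
Let $\rhobar$ be as in Theorem~\ref{theorem:main}. Let $\psi:G_{F^+,S}\rightarrow\OL^\times$ lift $\det\rhobar$, and for each $v\in S$ let $\rho_v:G_v\rightarrow\GL_2(\OL)$ be a lift of $\rhobar|G_v$ with determinant $\psi$. There is a constant $c$ such that, for every $m\ge1$, there are a set of primes $Q$ with $\prod_{v\in Q}\mathbf{N}v\le p^{cm}$ and a lift
$$\rho:G_{F^+,S\cup Q}\rightarrow\GL_2(\OL/p^m)$$
with $\rho|G_v\simeq\rho_v\bmod p^m$ for all $v\in S$.
\end{prop}

\begin{proof}
Put $W=\ad^0\rhobar$. For each non-zero class $\kappa\in H^1(G_{F^+,S},W(1))$ there is a $\gamma\in G_{F^+(\zeta_{p^m})}$ such that $\rhobar(\gamma)$ has distinct eigenvalues and $\kappa(\gamma)\notin(\gamma-1)W$ (\cite{DDT}, proof of Theorem~2.49). These two conditions depend only on the image of $\gamma$ in the Galois group of a finite extension $L/F^+$, which is independent of $m$ and which we may take to be ramified at all of $S$.

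Let $Q$ contain, for each $\kappa$, a prime which is unramified in $L(\zeta_{p^m})$ with Frobenius $\gamma$. This field is abelian over $L^{\langle\gamma\rangle}$, with conductor of norm $p^{O(m)}$. Weiss's form of Linnik's theorem (\cite{Weiss}, Theorem~6.1) bounds the least such prime by a fixed power of that norm. This gives the bound on $Q$.

Now lift $\rhobar$ one power of a uniformizer at a time, with determinant $\psi$. At $v\in Q$, every lift is a sum of two tame characters, and these extend as far as $\OL/p^m$ because $\mathbf{N}v\equiv1\bmod p^m$. At $v\in S$ we use $\rho_v$. By Poitou--Tate duality, the obstruction to a global lift with prescribed local lifts lies in the dual of $H^1(G_{F^+,S\cup Q},W(1))$. No non-zero class in this group vanishes at all places of $Q$. So the obstruction can be removed by changing the local lifts at $Q$ by elements of $H^1(G_v,W)$.
\end{proof}

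One may choose the $\rho_v$ above $p$ to be potentially semi-stable of weight two (\cite{Snowden}, Proposition~7.8.1). Thus $H(\cD)^A$ cannot be replaced by any function which is $o(\log H(\cD))$. It is natural to guess that a multiple of $\log H(\cD)$ suffices, but we cannot prove this. Our argument loses the degree of the Hecke field in~\eqref{eq:liouville}. A similar loss separates the bounds of~\cite{MP} from Szpiro's conjecture.

The constant $A$ depends on $\rhobar$ mainly through the field $F'$, and we have not made it explicit. The irreducibility of $\Sym^2\rhobar$ is used for the automorphy lifting theorems, and also to make $\bR$ finite over $\Lambda$. Without that finiteness, we do not know how to define the discriminant on which the proof rests.

\end{document}
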